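\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,mathtools,hyperref}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{assumption}{Assumption (Gauss)}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\negl}{\mathrm{negl}}
\DeclareMathOperator{\GE}{GE}
\DeclareMathOperator{\std}{Std}
\DeclareMathOperator*{\avg}{avg}

\title{The roughness of four-dimensional minimal surfaces in random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

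\begin{document}

\begin{abstract}
We study harmonic minimal surfaces in an independent Gaussian environment in the critical dimension $d=4$, with one transversal direction and a fixed disorder strength. Fisher's functional renormalization group predicts heights of order $(\log L)^\zeta$, where $\zeta=0.2083\ldots$ is a nonlinear eigenvalue. For every disorder strength we prove that the height is asymptotically Gaussian, that its standard deviation $\sigma_L$ lies between $(\log L)^{\zeta-o(1)}$ and $(\log L)^{2/9+o(1)}$, and that the ground energy fluctuates on the scale $L^2\sigma_L^2/\sqrt{\log L}$. For a non-empty open set of disorder covariances and every sufficiently small fixed strength, we prove the full prediction $\sigma_L=(\log L)^{\zeta+o(1)}$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Dembin, Elboim, Hadas and Peled \cite{DEHP} proved that harmonic minimal surfaces in an independent environment are rough for $d\le4$ and flat for $d\ge5$. For $d=4$ they placed the height between $(\log\log L)^{1/5}$ and $\log L$. The order predicted in physics is $(\log L)^{0.2083\ldots}$. This exponent is not given by a scaling argument: it is selected by a nonlinear differential equation. Our purpose is to derive it from the lattice model.

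\subsection{The model}
Let $\Lambda_L=\{-L,\dots,L\}^4$ and $\lambda>0$. Among functions $\varphi:\Z^4\to\R$ vanishing outside $\Lambda_L$, let $\varphi^L$ minimize
\[
\frac12\sum_{x\sim y}(\varphi_x-\varphi_y)^2+\lambda\sum_{x\in\Lambda_L}\eta_{x,\varphi_x}.
\]
Write $\GE^L$ for the minimum and $\sigma_L=\std(\varphi^L_0)$.

\subsection{The disorder}
\begin{assumption}
The processes $\eta_{x,\cdot}$, $x\in\Z^4$, are independent copies of a continuous, centered, stationary Gaussian process. Its covariance function $R_0$ is Lipschitz, non-negative, compactly supported and not identically zero.
\end{assumption}
This covers the smoothed white noise $\eta^{\mathrm{white}}$ of \cite{DEHP} for every bump function.

\subsection{Main results}
\subsubsection{The exponent}
Fisher's equation \cite{Fisher} for an even function $R(t,u)$ is
\begin{equation}\label{F}
\partial_tR=\tfrac12(R'')^2-R''(t,0)\,R'',
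\end{equation}
where primes denote derivatives in $u$.

\begin{thm}[Fixed point]\label{thm:fp}
There is exactly one $\zeta$ for which \eqref{F} has a solution $t^{4\zeta-1}R(t^{-\zeta}u)$ with $R$ non-zero, non-negative, positive definite and $O(|u|^{-18})$. It satisfies $1/5<\zeta\le2/9$.
\end{thm}

The power $18$ is only a convenience. The solution is Fisher's short-range fixed point, for which numerical integration gives $\zeta=0.208298\ldots$ \cite{Fisher,LWC}. The decimal value plays no role in the proofs.

\subsubsection{Transversal and ground energy fluctuations}

\begin{thm}[All disorder strengths. (Gauss)]\label{thm:all}
Fix $\lambda>0$. As $L\to\infty$, the law of $\varphi_0^L/\sigma_L$ tends to the standard Gaussian, and
\[
(\log L)^{\zeta-o(1)}\le\sigma_L\le(\log L)^{2/9+o(1)}.
\]
There are $C,c>0$, depending on $R_0$ and $\lambda$, such that for all large $L$,
\begin{equation}\label{scaling}
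c\,\frac{L^2\sigma_L^2}{\sqrt{\log L}}\le\std(\GE^L)\le C\,\frac{L^2\sigma_L^2}{\sqrt{\log L}}.
\end{equation}
\end{thm}

The bounds \eqref{scaling} are the form that the scaling relation $\chi=2\xi+d-2$ takes at $d=4$.

Call $R_0$ \emph{attracted} if the solution of \eqref{F} started from $R_0$ converges, after rescaling, to the fixed point. The precise definition is in Section~\ref{sec:stab}.

\begin{thm}[Exact exponent. (Gauss)]\label{thm:exact}
The attracted covariances form a non-empty open set, for the norm $\sup_u(1+u^{18})|R_0(u)|$. If $R_0$ is attracted, there is $\lambda_0>0$ such that for each fixed $\lambda\in(0,\lambda_0)$,
\[
\sigma_L=(\log L)^{\zeta+o(1)},\qquad \std(\GE^L)=L^2(\log L)^{2\zeta-\frac12+o(1)}.
\]
\end{thm}

We do not prove that every $R_0$ is attracted. The examples we construct are close to the fixed point, and we do not know whether they arise from non-negative bump functions. For general $R_0$ and $\lambda$, the gap between $0.2083$ and $2/9=0.2222\ldots$ therefore remains. Section~\ref{sec:open} reduces it to a deterministic question about \eqref{F}.

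\subsection{Background and comparison with previous work}
Equation \eqref{F}, the cusp of $R''$ at the origin and the value of $\zeta$ are due to Fisher \cite{Fisher}. The prediction for $d=4$ is due to Emig and Nattermann \cite{EN}. The value $2/9$ was proposed by Halpin-Healy \cite{HH}. Le Doussal \cite{LD} identified $R$ with a covariance of ground energies, and Middleton, Le Doussal and Wiese \cite{MLW} measured it numerically. We use this identification.

The best published bounds that we know for independent disorder at $d=4$ are those of \cite{DEHP}: the height bounds quoted above, and energy fluctuations between $L^2/\sqrt{\log L}$ and $L^2$. Fractional Brownian disorder, whose predicted exponents follow from scaling, is studied in \cite{DEP}. From \cite{DEHP} we take the main identity and the resulting concentration of linear functionals (Lemma~\ref{lem:tilt}). We also use the Gaussian covariance formula and Poincar\'e inequality as in \cite{Chatterjee}. Our study of \eqref{F} adapts the Aronson--B\'enilan estimate \cite{AB} and Nash's Fourier argument \cite{Nash}.

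\subsection{Reader's guide}
Section~\ref{sec:prelim} contains the basic tools and an overview. Section~\ref{sec:apriori} gives a priori bounds. Section~\ref{sec:markov} shows that a cube feels its exterior only through one height. Section~\ref{sec:flow} derives \eqref{F} with power-law errors. Section~\ref{sec:pde}, which is deterministic and can be read separately, analyzes the equation. Section~\ref{sec:proofs} completes the proofs.

\section{Main identity, first consequences and overview}\label{sec:prelim}

\subsection{Notation}
Absorbing a constant into $R_0$, we assume $\lambda\le1$. Put $V_x=\lambda\eta_{x,\cdot}$. In Sections~\ref{sec:prelim}--\ref{sec:flow}, $N\ge\lambda^{-2}$ is a large integer, which counts dyadic scales, and $m=\lceil\log^2N\rceil$. All bounds there are uniform in $\lambda$.

A quantity is \emph{negligible}, written $\negl$, if it is $O(N^{-q})$ for every $q$. An example is $N^C2^{-m}$. An event holds \emph{w.h.p.} if its complement has negligible probability. We write $X\lesssim Y$ if $X\le(\log N)^CY$, w.h.p.\ when $X$ is random. Height differences will have all moments bounded by powers of $N$. Such bounds therefore pass to spatial averages and to expectations at negligible cost.

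A cube has \emph{level} $l$ if its side lies in $(2^{l-1},2^l]$. We write $\square_l(x)$ for the cube of side $2^l$ centered at $x$. For a cube $b$, let $x_b$ be its center, $Kb$ its concentric dilate, and $\hat b=100b$.

Let $A$ be minus the lattice Laplacian. Its Green function satisfies $G(x)=(4\pi^2|x|^2)^{-1}+O(|x|^{-4})$, see \cite[Section~4.3]{LL}. Fix a smooth radial cutoff $\vartheta$, decreasing from $1$ on $|x|\le1$ to $0$ on $|x|\ge3/2$. Put $\vartheta_l=\vartheta(2^{-l}\cdot)$ and
\[
\omega_l=\delta_0-A(\vartheta_lG),\qquad g_l=(\vartheta_{l+1}-\vartheta_l)G,\qquad \Phi_l(x)=(\omega_l*\varphi)_x .
\]
The kernel $\omega_l$ has total mass one and is supported where $\vartheta_l$ varies. It satisfies $|\omega_l|\le C16^{-l}$ and $|\nabla\omega_l|\le C32^{-l}$. Moreover $Ag_l=\omega_l-\omega_{l+1}$ and $\|\nabla g_l\|^2\le C4^{-l}$.

For a cube $b$ of level $l$, let $\cT(b)$ be the set of functions $f$ supported in $9b$ with $|Af|\le4^{-l}$. They satisfy $|f|\le C$ and $|\nabla f|\le C2^{-l}$.

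\subsection{Systems}
We need a class of boundary conditions that is preserved by conditioning. A \emph{system} in a cube $Q$ of level at most $2N$ is a Hamiltonian
\[
H(\varphi)=\tfrac12\|\nabla\varphi\|_Q^2+\sum_{x\in Q}(V_x+d_x)(\varphi_x)+\mathcal O(\varphi|_{\partial Q})
\]
on $\R^{Q\cup\partial Q}$. Here $\partial Q$ is the outer boundary, and the first term runs over edges meeting $Q$. The function $\mathcal O$ is deterministic, lower semicontinuous and submodular. It is finite somewhere, and infinite unless all boundary values are within $N^C$ of a given constant, the \emph{center}. The \emph{drift} $(d_x)$ is deterministic and $C^2$, with $G*\sup|d'|\le N^C$. It is zero unless mentioned.

Write $E=\min H$, and let $\varphi$ be the largest minimizer. A \emph{Dirichlet system} has constant boundary values.

We use two standard consequences of submodularity \cite{Topkis}.

\emph{Comparison.} Raising Dirichlet data, or lowering $d'$, raises $\varphi$. If in addition the potentials are changed arbitrarily on a set $S$, and the two ground states are correctly ordered on $S$, then they are ordered everywhere.

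\emph{Restriction.} Let $B$ be a cube in the interior of $Q$, and let $v$ be $\eta_{B^c}$-measurable. Condition on $\eta_{B^c}$, minimize over the exterior of $B\cup\partial B$, and forbid boundary values outside $[v-W,v+W]$, where $W\le N^C$. The result is a system in $B$. Its ground state equals $\varphi$ whenever $|\varphi-v|\le W$ on $\partial B$.

A cube $b$ of level $l\le N$ is \emph{deep} if its distance from $Q^c$ is at least $2^{l+2m}$.

\subsection{Shifts and frequencies}
Let $T_w$ replace each $V_x$ by $V_x(\cdot+w_x)$. These maps preserve the law of the disorder, so they form a unitary group on $L^2(\P)$. We write $T_w=e^{ik_w}$, where $k_w=\sum_xw_xk_x$ and the \emph{frequencies} $k_x$ are commuting self-adjoint operators. The norm and inner product of $L^2(\P)$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. The projection $\partial_S=1-\E[\,\cdot\mid\eta_{S^c}]$ commutes with all shifts. If $w$ is supported in $S$, then $k_w=k_w\partial_S$.

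For $f$ supported in $Q$, put
\[
X_f(\phi)=(f,A\phi+d'(\phi)),\qquad \mathcal D(f)=\|\nabla f\|^2+\sum_xf_x^2\sup|d_x''|.
\]
Testing the shifted Hamiltonian on $\phi-uf$ gives the main identity of \cite{DEHP} in the form
\begin{equation}\label{main}
T_{uf}E\le H(\phi)-uX_f(\phi)+\tfrac12u^2\mathcal D(f).
\end{equation}
In particular $ik_fE=-X_f(\varphi)$.

Let $\varphi^\gamma$ be the ground state of $H-(\gamma,\cdot)$. The same change of variables gives
\begin{equation}\label{tilt}
\varphi^{\gamma+Af}=f+T_f\varphi^\gamma
\end{equation}
if $f$ vanishes near $\partial Q$ and on the support of the drift. For a Dirichlet system it suffices that $f$ vanish outside $Q$.

\begin{lem}[{\cite[Section~2.3]{DEHP}}]\label{lem:tilt}
Let $f$ be supported in $S\subset Q$. Given $\eta_{S^c}$, the variable $X_f(\varphi)$ has mean zero, and
$\P(|X_f(\varphi)|>y\mid\eta_{S^c})\le C\exp\big(-cy^4/(\lambda^2|S|\mathcal D(f)^2)\big)$.
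\end{lem}
\begin{proof}
Given $\eta_{S^c}$, the energies $E$ and $T_{uf}E$ have the same law. This law is sub-Gaussian with variance proxy $C\lambda^2|S|$. Use \eqref{main} with $u\to0^\pm$ for the mean, and with $u=\pm y/\mathcal D(f)$ for the tail.
\end{proof}

Thus each increment $\Phi_l-\Phi_{l+1}$ has tail $Ce^{-cy^4/\lambda^2}$. Also
\begin{equation}\label{bare}
\langle E,|k_x|E\rangle\le\|k_xE\|\,\|\partial_{\{x\}}E\|\le C .
\end{equation}

\subsection{First consequences}

\begin{lem}\label{lem:window}
For any system, possibly with drift, all heights are within $N^C$ of the center, with probability at least $1-e^{-N^3}$. For a Dirichlet system of level $j$ with boundary value $v$, we have $|\Phi_l(x)-v|\lesssim\sqrt\lambda$ whenever $l\ge j-20m$ and $\square_{l+3}(x)\subset Q$.
\end{lem}
\begin{proof}
In the Dirichlet case $\Phi_l(x)-v=X_f(\varphi)$ with $f=G_Q\,\omega_l(\cdot-x)$, where $G_Q$ is the Dirichlet Green operator. We have $|f(y)|\le C(2^l+|y-x|)^{-2}$. Cut $f$ into smooth dyadic pieces. By Caccioppoli's inequality, the piece of level $i$ has Dirichlet energy at most $C4^{-i}$. Lemma~\ref{lem:tilt} gives the second claim.

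With $\delta_x$ in place of $\omega_l(\cdot-x)$, a union bound gives the first claim. A general system lies between two Dirichlet systems with forces $\pm\sup|d'|$, and \eqref{tilt} removes these forces.
\end{proof}

\begin{lem}[Response]\label{lem:resp}
Let $b$ be deep, of level $l$. A drift is allowed outside $\square_{l+m+3}(x_b)$.
\begin{enumerate}
\item If $f\in\cT(b)$ and $N^{-2}\le u\le N$, then $\E|T_{uf}\varphi_x-\varphi_x|\le Cu$ for all $x$.
\item Let $\varphi'$ be the ground state after resampling $V$ in $\hat b$, adding a drift there, or both. Then $\E|\varphi_x'-\varphi_x|$ is negligible for $|x-x_b|\ge2^{l+m-1}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\gamma$ be supported in $\hat b$, with $|\gamma|\le N^C4^{-l}$. Put $f_\gamma=\vartheta_{l+m}(\cdot-x_b)\,G*\gamma$. Then $\tilde\gamma=\gamma-Af_\gamma$ has negligible $\ell^2$ norm.

On the window of heights given by Lemma~\ref{lem:window}, the linear potential with slopes $\tilde\gamma$ agrees with a Cameron--Martin shift of negligible norm. Hence the laws of $\varphi^{\tilde\gamma}$ and $\varphi$ are at negligible total variation distance. By \eqref{tilt},
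\[
\E(\varphi_x^\gamma-\varphi_x)=f_\gamma(x)+\negl.
\]

For (1), both $\varphi$ and $T_{uf}\varphi+uf$ lie between $\varphi^{-\gamma}$ and $\varphi^\gamma$, where $\gamma=u|Af|$. For (2), take $\gamma=N^C4^{-l}\one_{\hat b}$ with $C$ large. By Lemma~\ref{lem:window}, w.h.p.\ $\varphi^{-\gamma}\le\varphi,\varphi'\le\varphi^\gamma$ on $\hat b$, and then everywhere by comparison. Finally, $f_\gamma(x)$ is negligible in the stated range.
\end{proof}

\begin{lem}[Summing over scales]\label{lem:sum}
Fix $x$. Let $e_l$, $20m\le l\le 2N$, have mean zero given the disorder outside $\square_{l+4}(x)$. Suppose that $\|\partial_{\square_{l-20m}(x)}e_l\|$ is negligible. Then
\[
\Big\|\sum e_l\Big\|^2\le Cm\sum\|e_l\|^2+\negl.
\]
Suppose also that $|e_l|\lesssim y$ with $y\ge N^{-1}$, and that w.h.p.\ the second moment of $e_l$ given the disorder outside $\square_{l+10m}(x)$ is at most $v_l+\negl$. Then $|\sum e_l|\lesssim y+(\sum v_l)^{1/2}$.
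\end{lem}
\begin{proof}
Average $e_l$ over the disorder in $\square_{l-20m}(x)$. Along each residue class modulo $30m$, the resulting variables are martingale differences. Use orthogonality for the first bound, and Freedman's inequality \cite{Freedman} after truncation for the second.
\end{proof}

Put $N_l=\max(l,\lceil\lambda^{-2}\rceil)$ and $m_l=\lceil\log^2N_l\rceil$. Define
\[
\bar a_l=\sup\,16^{-l}\|k_fE\|^2\le C\lambda .
\]
The supremum is over $f\in\cT(\square_l)$ supported in $8\square_l$, and over systems in $\square_{l+5m_l+4}$ whose boundary values are confined within $N_l^{10}$ of the center. This quantity does not depend on $N$. Set
\[
h_j^2=1+\sum_{l\le j}\bar a_l,\qquad h^2=h_N^2+\lambda N^{1/3},\qquad \Gamma=(\lambda N^{1/10})^{1/2}.
\]
Then $\Gamma\le\min(hN^{-1/9},\sqrt h)$. For a deep cube $b$ of level $j$, define its \emph{ambient height}
\[
\xi_b=\E\big[\Phi_{j+m}(x_b)\mid\eta_{\hat b^c}\big].
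\]

\begin{lem}\label{lem:height}
For $x\in\hat b$ and $0\le i\le j+m$, we have
$|\Phi_i(x)-\xi_b|\lesssim\Gamma+\big(\sum_{l=i}^j\bar a_l\big)^{1/2}$.
The bound for $i=0$ also holds for $\varphi_x$. In particular $|\varphi_x-\xi_b|\lesssim h$.
\end{lem}
\begin{proof}
By Lemmas~\ref{lem:window} and~\ref{lem:resp}(2), $\Phi_{j+m}(x)-\xi_b$ is negligible, uniformly in $x\in\hat b$. Apply Lemma~\ref{lem:sum} to $e_l=\Phi_l(x)-\Phi_{l+1}(x)$. The top and bottom $O(m)$ levels, and the levels with $N_l<N^{1/10}$, contribute $\lesssim\Gamma$ by Lemma~\ref{lem:tilt}.

For any other level, let $B=\square_{l+5m_l+4}(x)$. By Lemma~\ref{lem:tilt} and a union bound, w.h.p.\ all increments up to level $l+7m$ are at most $N_l$ on $\partial B$. Hence $|\varphi-\xi_B|\le N_l^{10}$ on $\partial B$. By restriction, the conditional second moment of $e_l$ is w.h.p.\ at most $C\bar a_l+\negl$.
\end{proof}

For a cube $Q$, let $U_Q(u)$ be the centered ground energy of the Dirichlet system with boundary value $u$. Then $U_Q(u)=T_{u\one}U_Q$, where $U_Q=U_Q(0)$. The central objects are
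\[
R_Q(u)=|Q|^{-1}\langle U_Q(u),U_Q\rangle,\qquad s_Q=1+\avg_{x\in Q}\E\varphi_x^2 ,
\]
where $\varphi$ has boundary value $0$. For side $2^j$ we write $R_j$ and $s_j$, and $\mu_j$ for the spectral measure of $R_j$.

Let $V^\sigma$ be a copy of $V$ with correlation $\sigma$. The Gaussian covariance formula reads
\begin{equation}\label{cov}
R_Q(u)=\lambda^2\int_0^1\avg_{x\in Q}\E R_0\big(u+T_{u\one}\varphi_x(V)-\varphi_x(V^\sigma)\big)\,d\sigma .
\end{equation}
Consequently
\begin{equation}\label{Rbasic}
R_j\ge0,\qquad \int R_j\ge\lambda^2\!\int R_0,\qquad R_j(u)\le\negl\cdot u^{-18}\ \text{ for }|u|\ge(\log N)^Ch .
\end{equation}
For the second bound, note that the first Wiener chaos contributes exactly $\lambda^2\int R_0$ and the remainder is positive definite. The third follows from Lemmas~\ref{lem:window} and~\ref{lem:height}, since the sites within $2^{j-m}$ of the boundary form a negligible fraction.

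\subsection{Overview of the proof}
Suppose that the disorder in a cube $b$ enters the total energy only through $U_b(\xi_b)$. Resampling cubes and expanding to second order in $\xi_b$ then leads to \eqref{F}. Two difficulties arise.

First, the exterior of $b$ might transmit more information than one height. We exclude this by showing that two ground states in the same disorder are essentially ordered. The proof uses rare regions in which the disorder acts as a negative mass and amplifies any failure of order.

Second, the forces might have a sizeable part which oscillates rapidly with the height. Such a part is invisible in the energy, yet it would act as a temperature. We control it with the triangle inequality $|k_{f+g}|\le|k_f|+|k_g|$ for frequencies.

All errors are powers of $N$ relative to the size of $R_N$ itself. This is what allows $\lambda$ to stay fixed while the number of scales tends to infinity.

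\section{A priori estimates}\label{sec:apriori}

Let $b_0$ be a deep cube of level $l\ge100m$. We consider three kinds of pairs $(E^1,\varphi^1)$, $(E^2,\varphi^2)$:
\begin{itemize}
\item[(a)] $(T_{uf}E,T_{uf}\varphi)$ and $(E,\varphi)$, with $f\in\cT(b_0)$ and $N^{-2}\le u\le N$;
\item[(b)] $(E,\varphi)$ and the Dirichlet system in $b_0$ with boundary value $\xi_{b_0}$;
\item[(c)] $(E,\varphi)$ and the trivial pair $(0,\xi_{b_0})$.
\end{itemize}
Put $Z=E^1-E^2$ and $\delta=\varphi^1-\varphi^2$. Let $S=20b_0$ in case (a), and $S=b_0$ otherwise.

For $l/2\le i\le l-4m$, let $\cB_i$ be the set of dyadic cubes of level $i$ at distance at least $2^{l-m}$ from $S^c$. For $b\in\cB_i$, let $Y_b=\xi_b^1-\xi_b^2$ be the difference of the two ambient heights. By Lemmas~\ref{lem:window} and~\ref{lem:height}, $|Y_b|\lesssim h$ and $|\delta_x|\lesssim h$ for $x\in\hat b$.

Let $\kappa_i$ be the uniform law on $[-2^{i-5},2^{i-5}]^4$, and put $\pi_i=\kappa_i*\kappa_{i-8}*\kappa_{i-16}*\cdots$. Take a smooth partition of unity $(\chi_b')$ indexed by the dyadic cubes of level $i$, with $\chi_b'$ supported in $2b$ and bounded below on $\frac32b$. Then the functions $\chi_b=\pi_i*\chi_b'$ also form a partition of unity, and $\chi_b\ge c$ on $b$. Put
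\[
F_b=(A\chi_b,\delta)=-ik_{\chi_b}Z .
\]

\begin{lem}\label{lem:pair}
The following hold.
\begin{enumerate}
\item If $y\ge(\log N)^C\Gamma$ and $\cA$ is any event, then
\[
\sum_i\sum_{b\in\cB_i}\E[F_b^2;\,\cA,\ |Y_b|\le y]\le Cy\sum_{x\in S}\E[|\delta_x|;\cA]+\negl\cdot|S| .
\]
\item Assume $u\le h$ in case (a). For $b\in\cB_i$ and $\cA\in\sigma(\eta_{\hat b^c})$,
\[
\|\one_\cA\partial_bZ\|^2\lesssim h^2\,\E[F_b^2;\cA]+\negl\cdot|b| .
\]
\item In cases (b) and (c), for $\cA\in\sigma(\eta_{\hat b_0^c})$,
\[
\|\one_\cA\partial_{b_0}Z\|^2\lesssim\frac{h^3}l\sum_{x\in b_0}\E[|\delta_x|;\cA]+\negl\cdot|b_0| .
\]
\end{enumerate}
\end{lem}
\begin{proof}
(1) Extend $\delta|_S$ by zero. Let $\mathsf v_i(x)$ be the variance of $\pi_i*\delta$ under $\kappa_{i+8}(x-\cdot)$. The function $A\chi_b'$ has sum zero and bounded $\ell^2$ norm, so $F_b^2\le C\sum_{x\in b}\mathsf v_i(x)$.

Up to a negligible error, $\pi_i*\varphi$ equals $\pi_i*\Phi_{i-m}$. So by Lemma~\ref{lem:height}, on $\{|Y_b|\le y\}$ we have w.h.p.\ $|\pi_i*\delta|\le2y$ on $20b$.

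Let $\Psi$ be even, with $\Psi(0)=0$ and $\Psi''=\one_{[-2y,2y]}$. The difference $\sum\Psi(\pi_i*\delta)-\sum\Psi(\pi_{i+8}*\delta)$ is a sum over $x$ of non-negative Jensen gaps. For $x\in b$ as above, the gap equals $\mathsf v_i(x)/2$. Telescope in $i$ and use $\Psi(\delta)\le2y|\delta|$.

(2) Let $w=W\chi_b$, where $W=(\log N)^Ch$ with $C$ large. Condition on $\eta_{b^c}$ and apply the covariance formula to $E^\alpha$ and $T_wE^{\alpha'}$, for $\alpha,\alpha'\in\{1,2\}$. The result is a sum over $x\in b$ of values of $R_0$, taken at $W\chi_b(x)$ plus a height difference.

Neither $T_w$ nor resampling in $b$ changes the ambient heights of $b$. That height difference is therefore $\lesssim h$. As $R_0$ has compact support, $\langle\one_\cA\partial_bZ,T_w\partial_bZ\rangle=\negl\cdot|b|$. Hence
\[
2\|\one_\cA\partial_bZ\|^2-\negl\cdot|b|\le\|\one_\cA(1-T_w)Z\|^2\le W^2\|\one_\cA k_{\chi_b}Z\|^2 .
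\]

(3) Apply the Efron--Stein inequality to the cubes of $\cB_i$ and the leftover region. The latter contributes at most $C$ times its volume. Use (2), average over $i$, and apply (1) with $y=(\log N)^Ch$.
\end{proof}

\begin{prop}\label{prop:apriori}
For $b_0$ as above and $f\in\cT(b_0)$,
\begin{equation}\label{apriori}
\|\partial_{b_0}E\|^2\lesssim\frac{h^4}l\,16^l,\qquad \|k_fE\|^2\lesssim16^l\min\Big(\frac{h^2}l,\frac{\lambda h^{1/4}}{\sqrt l}\Big).
\end{equation}
Moreover $R_j(0)\lesssim h^4/j$ for $200m\le j\le N$, and
\begin{equation}\label{hrange}
(\lambda^2N)^{1/5}\lesssim h\lesssim(\lambda^2N)^{2/7}.
\end{equation}
In particular $h\le2h_N$.
\end{prop}
\begin{proof}
The first bound is Lemma~\ref{lem:pair}(3) in case (c). The bound on $R_j(0)$ follows by the Efron--Stein inequality.

For the second bound we split $k_fE$ into dyadic frequency bands. By \eqref{main}, $u\mapsto T_{uf}X_f+u\|\nabla f\|^2$ is non-decreasing. Hence $\E|T_{uf}X_f-X_f|\le Cu4^l$. Since $|X_f|\lesssim4^l$, averaging over $u\le N^{-2}$ gives
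\begin{equation}\label{veryhigh}
\|\one_{|k_f|>2N^2}k_fE\|^2\lesssim N^{-2}16^l .
\end{equation}

For $N^{-2}\le u\le N$, take the pair (a), so that $Z=(T_{uf}-1)E$. We have $f=\sum_bf(x_b)\chi_b+O(2^{i-l})$. The triangle inequality for frequencies and \eqref{bare} give, for each $i$,
\begin{equation}\label{band}
cu\,\|\one_{1\le u|k_f|\le2}k_fE\|^2\le\langle Z,|k_f|Z\rangle\le C\sum_{b\in\cB_i}\langle Z,|k_{\chi_b}|Z\rangle+\negl\cdot16^l .
\end{equation}
Each summand is at most $\|F_b\|\,\|\partial_{\hat b}Z\|$, and $\hat b$ may be replaced here by the support of $\chi_b$. Also $\E|\delta_x|\le Cu$ by Lemma~\ref{lem:resp}.

For $u\le h$, use Lemma~\ref{lem:pair}(2), average over $i$, and use Lemma~\ref{lem:pair}(1). The right side of \eqref{band} is then $\lesssim u16^lh^2/l$. Frequencies below $1/h$ contribute at most $h^{-2}\|\partial_{9b_0}E\|^2$. There are $O(\log N)$ bands, so we obtain the bound $16^lh^2/l$.

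For the other bound, split each summand according to whether $|Y_b|\le y$, where $y=(\log N)^C\sqrt h$. The Gaussian Poincar\'e inequality and the bound $\E|Y_b|\le Cu$ give
\[
\|\partial_{\hat b}Z\|^2\le C\lambda^2u|b|,\qquad \|\one_{|Y_b|>y}\partial_{\hat b}Z\|^2\le C\lambda^2u|b|/y .
\]
By Lemma~\ref{lem:pair}(1), the average over $i$ of the right side of \eqref{band} is $\lesssim\lambda u16^l(\sqrt{y/l}+\sqrt{h/(yl)})$. Frequencies below $1/N$ contribute at most $CN^{-2}16^l$. This proves \eqref{apriori}.

Apply \eqref{apriori} with $N_l$ in place of $N$ and sum over $l$. This gives $h^2\lesssim\lambda h^{1/4}\sqrt N$, which is the upper bound in \eqref{hrange}. The lower bound follows from \eqref{Rbasic}, since $\lambda^2\lesssim hR_N(0)\lesssim h^5/N$.
\end{proof}

From now on fix a constant $C_*$ and put $J=[N/\log^{C_*}N,\,N]$. In the next two sections all levels are at least $\frac18\min J$, and the exponents hidden in $\lesssim$ may depend on $C_*$. At these levels $\bar a_l\lesssim h^2/N$. By Lemma~\ref{lem:height},
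\begin{equation}\label{short}
\text{the displacement accumulated over $n$ levels is }\lesssim\Gamma+h\sqrt{n/N}.
\end{equation}

\section{The ambient height determines the local state}\label{sec:markov}

\begin{prop}\label{prop:markov}
There is $c_0>0$ with the following property. Let $b$ be a deep cube of level $l\ge\frac14\min J$, and let $\psi$ be the Dirichlet ground state in $b$ with boundary value $\xi_b$. For every $\cA\in\sigma(\eta_{\hat b^c})$,
\begin{align}
\avg_{x\in b}\E[|\varphi_x-\psi_x|;\cA]&\lesssim N^{-c_0}h\,\P(\cA)+\negl,\label{L1}\\
\|\one_\cA(\partial_bE-U_b(\xi_b))\|^2&\lesssim\big(N^{-c_0}\P(\cA)+\negl\big)\,|b|\,h^4/N.\label{markov}
\end{align}
\end{prop}
\begin{proof}
The second bound follows from the first by Lemma~\ref{lem:pair}(3). To prove the first, condition on $\eta_{\hat b^c}$ and put $v=\xi_b$ and $\delta=\varphi-\psi$. Each estimate below either holds conditionally or holds w.h.p., so we omit $\cA$ from the notation. For a small constant $c_1>0$, set
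\[
K=N^{c_1},\qquad n=\lfloor N^{1-c_1}\rfloor,\qquad T=\lfloor h^2/(K^2\lambda)\rfloor,\qquad j=l-n,\qquad j'=j-10m(T+1).
\]
By \eqref{hrange}, $N^{1/4}\le T\le N^{3/5}$.

\emph{Step 1: an amplifying drift.} Fix $z\in b$ at distance at least $2^{l-m}$ from $b^c$, and center all kernels at $z$. Write $\Phi_i(\phi)=(\omega_i*\phi)_z$.

Define $c_i$ for $j'\le i<j$ as follows. Start from $c_{j'}=1$. Multiply by $K^{1/T}$ at each of the $T$ levels $j'+10m,\,j'+20m,\dots$, and keep the value constant at all other levels. Put
\[
g=\sum_ic_ig_i,\qquad \mathsf m=g^{-1}\sum_{j'<i<j}(c_i-c_{i-1})\omega_i ,
\]
with $\mathsf m=0$ where the sum vanishes. Then $Ag-\mathsf mg=\omega_{j'}-K\omega_j$. The function $\mathsf m$ is supported on $T$ well separated annuli, and $|\mathsf m_x|\le C(\log K)T^{-1}|x-z|^{-2}$.

Let $W=K^{C_0+1}h$, with $C_0$ determined below. Convolving $R_0$ with a truncated quadratic gives a function $q$ with $q(u)=u^2/2$ for $|u|\le W$, with $|q''|\le C$, and with squared Cameron--Martin norm at most $CW^5$. Define the drift
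\[
d_x(u)=-\mathsf m_x\,q(u-v).
\]
By \eqref{hrange}, its squared Cameron--Martin norm relative to $V$ is $\lesssim W^5/(\lambda^2T)$, and this is at most $N^{0.9}$ if $c_1$ is small. If $|\phi-v|\le W$ on the support of $\mathsf m$, then
\begin{equation}\label{amp}
\sum_ic_iX_{g_i}(\phi)=\Phi_{j'}(\phi)-v-K(\Phi_j(\phi)-v).
\end{equation}

\emph{Step 2: the two ground states in the presence of the drift.} Let $\P^z$ be the law obtained by adding this drift, and let $\phi\in\{\varphi,\psi\}$. We record three facts.

First, by Lemma~\ref{lem:resp}(2), the drift changes $\phi$ negligibly on the support of $\omega_j$.

Second, the variables $X_{g_i}(\phi)$ satisfy the hypotheses of Lemma~\ref{lem:sum}. Indeed, Lemma~\ref{lem:resp}(2) applies across any of the drift-free gaps between the annuli. So their partial sums are $\lesssim\sqrt{\lambda T}\le h/K$, and the left side of \eqref{amp} is $\lesssim h$.

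Third,
\begin{equation}\label{fluct}
|\phi_x-\Phi_i(\phi)|\lesssim h\qquad\text{if }|x-z|\asymp2^i,\quad j'\le i\le j.
\end{equation}
To see this, note that the drift inside $\square_{i-3m}(x)$ has negligible Cameron--Martin norm. Restriction and Lemma~\ref{lem:height} then control the increments at $x$ below level $i-8m$. Each of the $O(m)$ further increments, at $x$ or at $z$, up to level $i+m$ is $\lesssim\sqrt\lambda+W/T$ by Lemma~\ref{lem:tilt}. At level $i+m$ the two centers are interchangeable.

The increment $\Phi_i(\phi)-\Phi_{i+1}(\phi)$ equals $X_{g_i}(\phi)-(g_i,d'(\phi))$. The last term is non-zero for at most $3T$ values of $i$. By \eqref{fluct} and the bound $|q'(u)|\le C|u|$, it is at most
\[
C\frac{\log K}T\big(|\Phi_{i+1}(\phi)-v|+(\log N)^Ch\big).
\]
Gronwall's lemma gives $|\Phi_i(\phi)-v|\lesssim K^{C_0}h$, with $C_0$ independent of $W$ and $c_1$. Thus \eqref{amp} holds, up to a negligible error, for $\varphi$, $\psi$ and $\varphi\vee\psi$. Together with \eqref{fluct}, this gives under $\P^z$
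\begin{equation}\label{upperamp}
\Phi_{j'}(|\delta|)\le|\Phi_{j'}(\delta)|+(\log N)^Ch\le K|\Phi_j(\delta)|+(\log N)^{C'}h .
\end{equation}

\emph{Step 3: the maximum $\varphi\vee\psi$ is a near-minimizer.} Let $H_b$ be the Dirichlet Hamiltonian in $b$ whose boundary value lies $N^C$ below the center, and let $E_b$ be its minimum. Let $\psi^+$ be its ground state under the constant force $\gamma=N^{C'}4^{m-l}$. We take $C$ large and then $C'$ large.

By \eqref{tilt} and Lemma~\ref{lem:window}, the following hold outside an event of probability $e^{-N^2}$:
\begin{itemize}
\item $\psi^+\le\varphi\wedge\psi$ on $\partial b$;
\item $\psi^+\ge\varphi\vee\psi$ at distance $2^{l-m-1}$ or more from $b^c$;
\item $H_b(\psi^+)\le E_b+C\gamma^24^l|b|\le E_b+4^l2^{5m}$.
\end{itemize}
Each $\phi\in\{\varphi,\psi\}$ minimizes the energy in $b$ given its own boundary values, which it shares with $\phi\vee\psi^+$. Submodularity gives $H_b(\phi\wedge\psi^+)\le H_b(\psi^+)$. Put $\phi^\vee=(\varphi\vee\psi)\wedge\psi^+$. A second use of submodularity gives
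\begin{equation}\label{gap}
H_b(\phi^\vee)\le E_b+4^l2^{5m+1}.
\end{equation}

\emph{Step 4: the drift occurs spontaneously in many places.} Take a grid of points $z$ as in Step 1, with disjoint cells $\square_{j+3}(z)$. Under $\P^z$, the variable $\log(d\P^z/d\P)$ is Gaussian with mean and variance at most $N^{0.9}$. Hence $d\P^z/d\P\le2^{n/2}$ outside an event of $\P^z$-probability $e^{-N^{1.01}}$.

Up to a total variation error $e^{-N^{1.001}}$, the law $\P$ can therefore be sampled as follows. Mark the cells independently with a probability $p\asymp2^{-n/2}$. In a marked cell use a fresh disorder plus the drift. In an unmarked cell use a residual law. Given that the cell of $z$ is marked, the whole disorder has law $\P^z$, up to the same error.

Fix $i\in[j',j)$, and let $f$ be the sum of $4^ig_i(\cdot-z)$ over the marked $z$. Given the marks, $T_{uf}E_b$ and $E_b$ have the same mean. Let $\mathsf n$ be the expected number of marks. Then \eqref{main} and \eqref{gap} give
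\[
|\E X_f(\phi^\vee)|\le 4^l2^{5m+2}/u+Cu4^i\mathsf n .
\]
Here $4^i\mathsf n\ge cp\,16^n4^{j'}\ge2^n4^l$. Take $u=2^{-n/4}$. It follows that $\avg_z\E^zX_{g_i}(\varphi\vee\psi)$ is negligible.

The corresponding means for $\varphi$ and $\psi$ vanish by Lemma~\ref{lem:tilt}. Since $|\delta|=2(\varphi\vee\psi)-\varphi-\psi$, the identity \eqref{amp} yields
\[
K\avg_z\E^z\Phi_j(|\delta|)=\avg_z\E^z\Phi_{j'}(|\delta|)+\negl .
\]
Insert \eqref{upperamp} and remove the drift by the first fact of Step 2. By \eqref{short} and Lemma~\ref{lem:window}, we obtain
\[
\avg_z\E\Phi_j(|\delta|)\lesssim\avg_z\E|\Phi_j(\delta)|+h/K\lesssim N^{-c_1/2}h .
\]
Average over translates of the grid. Since $\omega_j$ has total mass one, this is \eqref{L1} with $c_0=c_1/2$.
\end{proof}

\section{The renormalization flow}\label{sec:flow}

Put $\ep=\min(c_0,10^{-2})/2000$, $\tau=\lfloor N^{1-500\ep}\rfloor$ and $\beta=\log2/(8\pi^2)$. A \emph{chain} is an increasing sequence of levels in $J$ whose gaps lie in $[\tau/2,\tau]$. We write $j'$ for the successor of $j$ in a chain.

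\begin{prop}\label{prop:flow}
There are smooth positive definite functions $\tilde R_j$, $j\in J$, such that $R_j-\tilde R_j$ is positive definite and bounded by $N^{-\ep}h^4/N$. Put $\tilde\Delta_j=-\tilde R_j''$ and $\tilde a_j=\tilde\Delta_j(0)$. For every chain, running from $j_-$ to $j_+$, there are $e_j\ge0$ with $\sum e_j\le N^{-\ep/3}$ such that the following hold.
\begin{enumerate}
\item Uniformly in $u$,
\begin{align*}
\tilde R_{j'}-\tilde R_j&=\beta(j'-j)\big(\tfrac12\tilde\Delta_j^2-\tilde a_j\tilde\Delta_j\big)+O(e_jh^4/N),\\
s_{j'}-s_j&=\beta(j'-j)\tilde a_j+O(e_jh^2).
\end{align*}
\item $h_{j_+}^2-h_{j_-}^2\le C(s_{j_+}-s_{j_-})+N^{-\ep/4}h^2$.
\item For each $u$, $R_{j'}(u)=\E R_j(u+X)+O(e_jh^4/N)$. Here $X$ is centered, $|X|\lesssim h\sqrt{\tau/N}$, and $\E X^2\le4(s_{j'}-s_j)+Ce_jh^2$.
\item At the center of a Dirichlet cube of level $j_+$ with boundary value $0$, the variable $\Phi_{j_-}$ is within $N^{-\ep/3}h$ in $L^2$ of a sum $\sum_jZ_j$. The $Z_j$ are independent and centered, with variances $\beta(j'-j)\tilde a_j+O(e_jh^2)$, and $\sum_j\E[Z_j^2;|Z_j|>N^{-\ep}h]\le N^{-\ep/3}h^2$.
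\end{enumerate}
In the last step of the chain, any cube of level $j_+$ may replace the cube of side $2^{j_+}$.
\end{prop}

\subsection{Smoothing by Cauchy noise}
Let $\chi$ be a smooth probability kernel of level $\lfloor\frac14\min J\rfloor$. Put
\[
\cN=\sum_y|k_{\chi(\cdot-y)}|,\qquad \theta=N^{-50\ep}h,\qquad P=e^{-\theta\cN}.
\]
The operator $P$ averages over the random shift $\theta\sum_y\mathsf C_y\chi(\cdot-y)$, where the $\mathsf C_y$ are independent standard Cauchy variables. The reason for this choice is the inequality
\begin{equation}\label{dom}
|k_{\chi*f}|\le\|f\|_\infty\,\cN .
\end{equation}

Let $Q$ have level at least $\frac12\min J$. If the support $B$ of $\chi(\cdot-y)$ is deep in $Q$, then \eqref{apriori} gives
\[
\langle U_Q,|k_{\chi(\cdot-y)}|U_Q\rangle\le\|k_{\chi(\cdot-y)}U_Q\|\,\|\partial_BU_Q\|\lesssim h^3/N.
\]
The other $y$ form a negligible fraction and are handled by \eqref{bare}. Therefore
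\begin{equation}\label{cost}
\langle U_Q,\cN U_Q\rangle\lesssim|Q|h^3/N,\qquad\int|k|\,d\mu_j\lesssim h^3/N .
\end{equation}

Define $\tilde U_Q=P^{1/2}U_Q$, and let $\tilde R_Q$ be its covariance per unit volume. Then $R_Q-\tilde R_Q$ is positive definite, and
\begin{equation}\label{smooth}
R_Q(0)-\tilde R_Q(0)\lesssim\theta h^3/N,\qquad|\partial_u^q\tilde R_Q|\lesssim\theta^{-q}h^4/N\quad(q\le3).
\end{equation}

\subsection{Linearizing the forces}
Put $K_0=N^{2\ep}/h$, $K_1=N^{6\ep}/h$ and $K_2=N^{24\ep}/h$. Define
\[
\phi_l=\sup\,16^{-l}\|\one_{|k_f|>K_2}k_fE\|^2,
\]
where the supremum is over systems, deep cubes $b_0$ of level $l$, and $f\in\cT(b_0)$.

\begin{lem}\label{lem:lin}
Let $b_0$ be deep, of level $l$, and let $f\in\cT(b_0)$ be supported in $8b_0$. Let $l-3\tau\le j\le l-m$. Suppose that $v$ is $\eta_{(10b_0)^c}$-measurable and $|\xi_{b_0}-v|\lesssim h\sqrt{\tau/N}$. Put $\Xi=\sum_bf(x_b)\tilde U_b'(v)$, summed over a tiling by cubes of side $2^j$. Then
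\[
\|ik_fE-\Xi\|^2\lesssim16^l\big(\phi_l+N^{-2\ep}h^2/N\big).
\]
If $v$ is deterministic, then also $\|P^{1/2}ik_fE-\Xi\|^2\lesssim16^lN^{-150\ep}h^2/N$.
\end{lem}
\begin{proof}
Let $\tilde f=\chi*f$. By Lemma~\ref{lem:tilt}, $4^{-l}\|k_{f-\tilde f}E\|$ is negligible. Let $S$ be the union of the tiles meeting the support of $f$ or $\tilde f$. Put $\Sigma=\sum_{b\subset S}U_b(v)$ and $Z=\partial_SE-\Sigma$.

By \eqref{short} and \eqref{cost}, $\|U_b(\xi_b)-U_b(v)\|^2\lesssim N^{-250\ep}|b|h^4/N$. The Efron--Stein inequality and \eqref{markov} then give
\[
\|Z\|^2\lesssim N^{-250\ep}16^lh^4/N.
\]

Define $P_S$ like $P$, keeping only the kernels that meet $S$. It does not act on $v$, and it agrees with $P$ on each $U_b$. Up to a negligible error relative to $4^l$, we have $P_S^{1/2}ik_{\tilde f}\Sigma=\Xi$. This follows from \eqref{dom}, because $f$ varies by $O(2^{-m})$ near each tile and the terms are orthogonal. Also $\|P_S^{1/2}k_{\tilde f}Z\|\le C\|Z\|/\theta$. This gives the second claim with $P_S$ in place of $P$. For deterministic $v$, the remaining factor of $P^{1/2}$ is a contraction fixing $\Xi$.

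For the first claim it remains to note that
\[
\|(1-P_S^{1/2})k_{\tilde f}E\|\le4^l\sqrt{\phi_l}+K_2\|Z\|+K_2\|(1-P_S^{1/2})\Sigma\| .
\]
By \eqref{cost}, the square of the last norm is $\lesssim16^l\theta h^3/N$.
\end{proof}

\subsection{One step}
Let $Q$ be a Dirichlet cube of level $j'$ with boundary value $0$, where $\tau/2\le j'-j\le\tau$. Tile it by cubes $b$ of side $2^j$. The tiles within $2^{j'-m}$ of the boundary form a negligible fraction, and we discard them from all averages. For the others, $|\xi_b|\lesssim h\sqrt{\tau/N}$ and $\E\xi_b=0$. Put $\varsigma=\avg_b\E\xi_b^2$.

In the notation of Proposition~\ref{prop:markov}, $\psi-\xi_b$ is independent of $\xi_b$. So \eqref{L1} gives
\begin{equation}\label{sstep}
s_Q-s_j=\varsigma+O(N^{-900\ep}h^2).
\end{equation}

\begin{lem}\label{lem:step}
With $t_j=\beta(j'-j)$, we have $t_j\tilde a_j\le\varsigma+N^{-560\ep}h^2$. In particular $\tilde a_j\lesssim h^2/N$. Moreover,
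\[
\tilde R_Q=\tilde R_j-\varsigma\tilde\Delta_j+\tfrac12t_j\tilde\Delta_j^2+O(N^{-550\ep}h^4/N).
\]
\end{lem}
\begin{proof}
Let $\mathsf N_p^b$ be the operator that independently resamples each tile other than $b$ with probability $1-p$. Differentiating the full resampling operator in $p$ gives
\[
\langle U_Q(u),PU_Q\rangle=\int_0^1\sum_b\langle T_{u\one}\partial_bU_Q,\ \mathsf N_p^bP\,\partial_bU_Q\rangle\,dp .
\]
Replace $\partial_bU_Q$ by $U_b(\xi_b)$, using \eqref{markov}. The ambient heights of the two copies are independent of the disorder in $b$ and of the Cauchy variables that act on $b$. Hence
\begin{equation}\label{scheme}
\tilde R_Q(u)=\int_0^1\avg_b\E\tilde R_j(u+X_{b,p})\,dp+O(N^{-900\ep}h^4/N).
\end{equation}
Here $X_{b,p}$ is the difference of two copies of $\xi_b$ whose covariance is $\langle T_{u\one}\xi_b,\mathsf N_p^bP\xi_b\rangle$.

Up to an error $\lesssim\Gamma$, we have $\xi_b=\sum_{l=j+m}^{j'-4m}X_{g_l}$, with the kernels centered at $x_b$. Apply the second part of Lemma~\ref{lem:lin} with $v=0$ to each term, and add the errors by Lemma~\ref{lem:sum}. With $g=\sum_lg_l$, this gives
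\begin{equation}\label{xilin}
\Big\|P^{1/2}\xi_b+\sum_{b'}g(x_{b'})\tilde U_{b'}'(0)\Big\|\lesssim N^{-75\ep}h\sqrt{\tau/N}.
\end{equation}
The asymptotics of $G$ give $\sum_{b'}g(x_{b'})^2|b'|=t_j+O(m)$. The covariance above is therefore $p\,t_j\tilde\Delta_j(u)+O(N^{-560\ep}h^2)$.

Taking $p=1$ and $u=0$ proves the first claim. For the second, expand \eqref{scheme} to second order. By \eqref{smooth}, the remainder is $\lesssim N^{-600\ep}h^4/N$.
\end{proof}

\subsection{High frequencies}
It remains to show that $\varsigma$ is close to $t_j\tilde a_j$.

\begin{lem}\label{lem:high}
$\sum_{l\in J}\phi_l\lesssim N^{-\ep}h^2$.
\end{lem}
\begin{proof}
\emph{Intermediate frequencies.} Let $\iota_j=\int_{K_0<|k|\le K_2}k^2\,d\mu_j$. By Lemma~\ref{lem:step}, one step lowers $\tilde R(0)-\tilde R(u)$ by at least $\frac12t_j(\tilde a_j-\tilde\Delta_j(u))^2$, up to the stated error. Sum along progressions of step $\tau$, average over their starting points, and use \eqref{cost}. For $|u|\le2/K_0$, this gives
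\[
\sum_{\frac12\min J\le j\le N-\tau}(\tilde a_j-\tilde\Delta_j(u))^2\lesssim N^{-2\ep}h^4/N .
\]
The average of $\tilde a_j-\tilde\Delta_j(u)$ over these $u$ controls the second moment of the spectral measure of $\tilde R_j$ beyond $K_0$. By \eqref{smooth}, passing to $\mu_j$ adds $\lesssim K_2^2\theta h^3/N$. For the top $\tau$ levels use $\iota_j\lesssim K_2h^3/N$. Altogether,
\begin{equation}\label{iota}
\sum_{\frac12\min J\le j\le N}\iota_j\lesssim N^{-\ep}h^2 .
\end{equation}

\emph{Transfer to high frequencies.} We refine \eqref{band} for $N^{-2}\le u\le1/K_2$. All levels $i$ now range over a window of length $n=N^{1-10\ep}$ ending at $l-4m$. By \eqref{short}, $|Y_b|\lesssim y_1$, where $y_1=N^{-5\ep}h$.

Let $\Psi(k)=\min(|k|,K_1)$. This function is subadditive, and $|k|\le\Psi(k)+k^2/K_1$. Approximate $\chi_b$ by a function that is constant on the cubes of level $i-m$, and use \eqref{bare} for the difference. This gives
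\[
\langle Z,|k_f|Z\rangle\le\frac C{K_1}\sum_{b\in\cB_i}\|F_b\|^2+C\sum_{b\in\cB_{i-m}}\|\Psi(k_{\one_b})^{1/2}\partial_bZ\|^2+\negl\cdot16^l .
\]
We average over $i$, and call a contribution \emph{small} if it is $\lesssim u16^lN^{-\ep}h^2/N$. By Lemma~\ref{lem:pair}(1), the first sum contributes $\lesssim u16^ly_1/(K_1n)$, which is small.

Split the second sum according to whether $|Y_b|\le y_0$, where $y_0=N^{-17\ep}h$. By Lemma~\ref{lem:pair}(1,2), the part with $|Y_b|\le y_0$ contributes $\lesssim u16^lK_1h^2y_0/n$, which is small.

The event $\cA=\{|Y_b|>y_0\}$ has probability at most $Cu/y_0$. On it, replace $\partial_bZ$ by
\[
U_b(\xi_b+Y')-U_b(\xi_b),\qquad Y'=Y_b+uf(x_b).
\]
By \eqref{bare}, the variation of $f$ on $b$ has a negligible effect. By \eqref{markov}, the replacement costs $\lesssim u16^lK_1N^{-c_0}h^4/(Ny_0)$, which is small. What is left, per unit volume, is
\[
2\,\E\Big[\int\Psi(k)(1-\cos kY')\,d\mu_{i-m}(k);\ \cA\Big].
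\]
We use $\E|Y'|\le Cu$ and \eqref{cost} to bound three ranges of $k$.
\begin{itemize}
\item The range $|k|\le K_0$ gives $\lesssim uy_1K_0^2h^3/N$, which is small.
\item The range $|k|>K_2$ gives $\lesssim(u/y_0)(K_1/K_2)h^3/N$, which is small.
\item The middle range gives at most $Cu\,\iota_{i-m}$.
\end{itemize}
Sum over the $O(\log N)$ bands and use \eqref{veryhigh}. We get $\phi_l\lesssim N^{-\ep}h^2/N+\avg_i\iota_{i-m}$. Now apply \eqref{iota}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flow}]
Repeat the derivation of \eqref{xilin} using the first part of Lemma~\ref{lem:lin}. It shows that $\xi_b$ itself differs from the linear expression by a variable of second moment $\lesssim\sum_{j\le l<j'}(\phi_l+N^{-2\ep}h^2/N)$. By Lemma~\ref{lem:high} and the Cauchy--Schwarz inequality, $\sum_j|\varsigma-t_j\tilde a_j|\lesssim N^{-\ep/2}h^2$. With Lemma~\ref{lem:step} and \eqref{sstep}, this proves (1).

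Take $v=\xi_{b_0}$ in Lemma~\ref{lem:lin}, and take $j$ in the chain. This gives
\[
\bar a_l\le C\tilde a_j+(\log N)^C(\phi_l+N^{-2\ep}h^2/N).
\]
Summing over $l$ proves (2). Statement (3) is \eqref{scheme} with $P$ replaced by the identity.

For (4), linearize the levels in $[j+m,\,j'-4m]$, with $v$ the ambient height of the central cube of level $j'-4m$. Let $Z_j$ be the resulting linear expression. It depends on the tiles in an annulus and on $v$. By stationarity, its law given the disorder outside that annulus does not depend on $v$. Revealing the disorder from the outside inwards shows that the $Z_j$ are independent. The errors add up by Lemmas~\ref{lem:sum} and~\ref{lem:high}. The last bound in (4) holds because the true increments are $\lesssim h\sqrt{\tau/N}$.
\end{proof}

\section{Fisher's equation}\label{sec:pde}

This section has its own notation. For a function $R(t,u)$, write
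\[
r=R(t,0),\quad \Delta=-R'',\quad a=\Delta(t,0),\quad D=a-\Delta,\quad f=\Delta/a,\quad I=\int R\,du .
\]
A \emph{solution} is a continuous $R$ which is even and positive definite in $u$, is $C^2$ in $u$ for almost every $t$, and satisfies \eqref{F} in integrated form. Then
\begin{equation}\label{basic}
\dot r=-\tfrac12a^2,\qquad\partial_t(r-R)=-\tfrac12D^2,\qquad\dot\mu=\tfrac12\nu*\nu-a\nu,
\end{equation}
where $\mu$ is the spectral measure and $\nu=k^2\mu$. Dividing the second identity by $u^2$ shows that $a$ is non-increasing. The equation is invariant under $R\mapsto c_1c_2^4R(c_1t,u/c_2)$.

\subsection{Well-posedness}

\begin{lem}\label{lem:wp}
Each continuous, even, positive definite function $R^0$ starts a unique solution $R$. Suppose that functions $R^n$, positive definite and $C^2$ in $u$, satisfy the integrated equation on $[0,T]$ up to uniformly vanishing errors, and that $R^n(0,\cdot)\to R^0$ uniformly. Then $R^n\to R$ locally uniformly and $a^n\to a$ in $L^2$.
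\end{lem}
\begin{proof}
\emph{Uniqueness.} For two solutions, let $\gamma=\sqrt{\mu_1\mu_2}$, computed with densities relative to a common dominating measure. Put $b=\int k^2\gamma$. The arithmetic--geometric mean and Cauchy--Schwarz inequalities give
\[
\dot\gamma\ge\tfrac12(k^2\gamma)*(k^2\gamma)-\tfrac12(a_1+a_2)k^2\gamma.
\]
Hence the derivative of $\int(\sqrt{\mu_1}-\sqrt{\mu_2})^2$ is at most $-\frac12(a_1-b)^2-\frac12(a_2-b)^2\le0$.

\emph{Convergence.} By \eqref{basic}, $\int(a^n)^2dt$ is bounded, and
\[
\int D^n(t,u)^2dt\le2(R^0(0)-R^0(u))+o(1).
\]
Mollifying $\Delta^n$ in $u$ changes it, in supremum norm, by at most an average of $D^n$ near $u=0$. The change is therefore uniformly small in $L^2(dt)$. The functions $R^n$ are asymptotically equicontinuous. Along a subsequence they converge locally uniformly, and then $\Delta^n$ converges in $L^2(dt)$, locally uniformly in $u$. The limit is a solution.

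\emph{Existence.} Restrict the initial measure to $|k|\le\sqrt K$, and solve the ordinary differential equation $\dot\mu=\frac12\one_{|k|\le K}\,\nu*\nu-a\nu$. Since $|k|$ is subadditive, the total discarded mass is at most $K^{-1}\int|k|\,d\mu(0)$, which tends to $0$. Now use the convergence statement.
\end{proof}

\begin{lem}\label{lem:AB}
For $t>0$ we have $\Delta''\le1/(3t)$. The function $\Delta$ is continuous, Lipschitz in $u$, and smooth in $u$ away from $0$. The slope $p=D'(t,0^+)$ exists and $\dot a=-p^2$. Locally in $t>0$, $p+Ct$ is non-decreasing.
\end{lem}
\begin{proof}
Fix $t_0>0$ and freeze the function $a$. Solve the third equation in \eqref{basic} from $e^{-\theta|k|}\mu(t_0)$, by monotone iteration of Duhamel's formula. By induction, the iterates are at most $e^{-\theta|k|}\mu$. The limit $R^\theta$ thus has bounded derivatives of all orders in $u$.

With $D^\theta=a-\Delta^\theta\ge0$, the function $\mathsf w=(\Delta^\theta)''$ solves
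\[
\dot{\mathsf w}=D^\theta\mathsf w''+4(D^\theta)'\mathsf w'-3\mathsf w^2.
\]
So $\mathsf w\le1/(3(t-t_0))$. The derivative of $r-R^\theta(t,0)$ is $-\frac12D^\theta(t,0)^2\le0$, so $R^\theta\to R$ as $\theta\to0$. This proves the first claim.

A bounded semiconcave function is Lipschitz, and continuity in $t$ follows by interpolation. Dividing the second identity in \eqref{basic} by $u^2$ gives $\dot a=-p^2$. The solutions we use decay at infinity, so $D>0$ for $u\ne0$, and interior parabolic regularity applies there. Finally, $\dot D=DD''+(D')^2-p^2\ge-Cu$, because $D''\ge-C$ and $D'\ge p-Cu$.
\end{proof}

Lemma~\ref{lem:AB} and everything below concern solutions with decaying initial data, in the classes defined next.

\subsection{The rescaled flow and its fixed point}
In the time $s=1+\int_0^ta$, the equation reads
\begin{equation}\label{stime}
\partial_sR=R''+\tfrac12af^2=(1-\tfrac12f)R'',\qquad \partial_sr=-a/2,\qquad |f|\le1 .
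\end{equation}
Let $w(u)=\min(1,(10/u)^{18})$. For $B\ge1$, let $\cC_B$ be the set of continuous positive definite functions with $0\le R\le Bw$ and $\int R=1$, with the uniform topology. For the solution started from $R\in\cC_B$, define
\[
\cS_sR=\sqrt s\,R(t(s),\sqrt s\,\cdot)/I(t(s)) .
\]
By scaling, $\cS_s\cS_{s'}=\cS_{ss'}$.

\begin{lem}\label{lem:class}
$\cS_s$ maps $\cC_B$ continuously into $\cC_{\max(1,B/s)}$, with precompact image if $s>1$. Moreover, $r\le C_Bs^{-1/4}$.
\end{lem}
\begin{proof}
The maximum principle preserves non-negativity and the decay $u^{-18}$. The invariance has three steps.

(i) \emph{Mass.} By the first form of \eqref{stime}, $I$ is strictly increasing.

(ii) \emph{Nash's argument.} The spectral density is at most $I/2\pi$ and has total mass $r$. Hence $a\ge\pi^2r^3/(3I^2)$. So $x=r\sqrt s/I$ satisfies $s\,\partial_sx\le-x$ whenever $x\ge1$. Therefore $x\le B_s$, where $B_s=\max(1,B/s)$.

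(iii) \emph{Tails.} In the region $|u|\ge10\sqrt s$, the function $B_sIs^{-1/2}w(u/\sqrt s)$ is a strict supersolution of $\partial_s=c\,\partial_u^2$ for every $c\le2$. Indeed, $2\cdot18\cdot19/100<15/2$. In the complementary region it dominates $R$ by (ii).

This proves the inclusion. On $\cC_B$ we have $R(0)\ge c_B$, so (ii) also shows that $s\to\infty$ as $t\to\infty$. Continuity follows from Lemma~\ref{lem:wp}. Precompactness follows from $a\le2B/(s-1)$.

For the last claim, let $y(u)=\min(u/2,\,(u+1)/4,\,18/u)$ and $\phi(u)=\exp(-\int_0^{|u|}y)$. Then $\phi\asymp w$. For $c\in[\frac12,\frac32]$, the quantity $c(y^2-y')-\frac12uy+\frac14$ is at most $-u^2/8$ on $(0,1)$, at most $-(u-1)^2/32$ on $(1,8)$, and negative on $(8,\infty)$. So $s^{-1/4}\phi(u/\sqrt s)$ is a supersolution of the second form of \eqref{stime}.
\end{proof}

By Schauder's theorem, $\cS_{2^{1/n}}$ has a fixed point in the convex set $\cC_1$. These fixed points lie in the precompact set $\cS_2\cC_1$. Any limit point $R^*$ is fixed by every $\cS_s$. The corresponding solution is self-similar, with $r\propto s^{-\alpha}$ and $I\propto s^{1/2-\alpha}$. By Lemma~\ref{lem:class}, $\frac14\le\alpha<\frac12$. Since $dt=ds/a$, after a shift of time we have $\sqrt s\propto t^\zeta$, where
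\[
\zeta=\frac1{4+2\alpha}\in\Big(\frac15,\frac29\Big].
\]
Stars will denote quantities attached to this solution. By interior estimates, the first three derivatives of $R^*$ are also $O(u^{-18})$.

\begin{lem}\label{lem:shape}
For $u>0$, we have $(R^*)'<0$ and $S^*>0$, where for any solution we put
\[
S=\big((\Delta')^2-p^2f\big)/a .
\]
\end{lem}
\begin{proof}
Normalize so that $t=a=1$, drop the stars, and put $M=-R'$. Then $p^2=1-2\zeta$, and
\begin{gather*}
R''+\tfrac12(R'')^2+\zeta uR'+(1-4\zeta)R=0,\qquad (1-f)f'+\zeta uf+(1-3\zeta)M=0,\\
(1-f)f''+\zeta uf'=(f')^2-p^2f .
\end{gather*}
By uniqueness for the first equation, $R>0$. Every critical point of $R$ is then a strict local maximum. Hence $M>0$ for $u>0$. By the second equation, $f$ has a single zero $u_0$, and $f'<0$ on $(0,u_0]$. So $S>0$ on $[u_0,\infty)$.

On $(0,u_0)$ let $e=(f')^2/f$. Then $e(0^+)=p^2>2\zeta$. Suppose that $e\le p^2$ somewhere. Then there is a point $u_1$ at which $e$ attains its minimum over $(0,u_1]$, with $2\zeta\le e(u_1)\le p^2$. At this point $e'\le0$, that is, $f''\ge e/2$. Also $|f'|>|f'(u_1)|$ on $(0,u_1)$, so $u_1|f'(u_1)|<1-f(u_1)$. The third equation gives
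\[
(e-p^2)f>(1-f)(e/2-\zeta)\ge0
\]
at $u_1$, a contradiction.
\end{proof}

\subsection{No solution decays faster than the fixed point}

\begin{prop}\label{prop:lower}
Every solution started in $\cC_B$ satisfies $r\ge c_Bs^{-\alpha}$.
\end{prop}
\begin{proof}
We first build a positive adjoint solution. Let $c=1-f^*$ and $M=-(R^*)'$, for the profile at $s=1$. Then $M>0$ and $cM''+\frac u2M'+(\alpha+\frac12)M=0$. The equation
\[
z''+\Big(\frac{2M'}M+\frac u{2c}\Big)z'=\frac z{2c}
\]
has a positive zeroth-order coefficient on the right. It therefore has a positive non-increasing solution on $(0,\infty)$. The function $\psi=Mz$ solves $c\psi''+\frac u2\psi'+\alpha\psi=0$. Hence $\varrho=c^{-1}\psi\exp(\int_0^u\frac{u'}{2c}\,du')$ is positive and solves
\[
(c\varrho)''-(\tfrac u2\varrho)'+\alpha\varrho=0 .
\]

Near $0$ we have $c\asymp u$, so $c\varrho$ is bounded and $(c\varrho)'=O(|\log u|)$. At infinity, the profile equation has one branch of order $u^{-2\alpha}$ and one Gaussian branch. Since $R^*=O(u^{-18})$, it lies on the latter. Hence $\varrho=O(u^2)$.

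Let $\sigma=s-2+\sigma_0$, with $\sigma_0>0$ small. For $s\ge2$ put
\[
F=f^*(u/\sqrt\sigma),\qquad \varrho_\sigma=\sigma^{\alpha-1/2}\varrho(u/\sqrt\sigma),\qquad \mathcal L(s)=\int_0^\infty(R-F^2r)\varrho_\sigma\,du .
\]
Then $\partial_s\varrho_\sigma=-((1-F)\varrho_\sigma)''$. Since $(f-F)^2\ge0$, equation \eqref{stime} implies the \emph{linear} inequality
\[
\partial_sR\ge(1-F)R''+F^2\partial_sr .
\]
Multiply by $\varrho_\sigma$ and integrate by parts over $[\eta,\infty)$. We have $R(\eta)-r=O(\eta^2)$ and $R'(\eta)=O(\eta)$. So the derivative of the truncated integral is at least $\kappa_\eta(\sigma)r-o(1)$, where $\kappa_\eta$ does not depend on $R$.

For the self-similar solution with time parameter $\sigma$, equality holds and $\mathcal L$ is constant. Hence $\kappa_\eta\to0$ as $\eta\to0$. It follows that $\mathcal L$ is non-decreasing for every solution.

At $s=2$ we have $r\ge c_B$ and $R\ge(r-C_Bu^2)_+$. As $\sigma_0\to0$, the lower limit of $\sigma_0^{-\alpha}\mathcal L(2)$ is therefore at least $r\int(1-(f^*)^2)\varrho>0$. So we may fix $\sigma_0$ with $\mathcal L(2)\ge c_B$. On the other hand, $R\le\min(r,\,C_Br\,w(u/\sqrt s))$ gives $\mathcal L(s)\le C_Brs^\alpha$ for $s\ge3$.
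\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fp}]
Existence was shown above. Any self-similar solution as in the theorem can play the role of $R^*$ in Proposition~\ref{prop:lower}. So any two of them have the same $\alpha$.
\end{proof}

\subsection{Stability of the fixed point}\label{sec:stab}
An \emph{ancient orbit} is a family $(R^{(s)})_{0<s\le1}$ in some $\cC_B$ with $R^{(s')}=\cS_{s'/s}R^{(s)}$ for $s\le s'$. By Lemma~\ref{lem:class}, it lies in $\cC_1$.

\begin{prop}\label{prop:stab}
There is $\ep_0>0$ such that the only ancient orbit staying within $\ep_0$ of $R^*$ is $R^*$.
\end{prop}
\begin{proof}
Throughout, $o(1)$ refers to $\ep_0\to0$. The orbit defines a solution $R$, with time $t=\int_0^sds'/a$. Let $R^*(t,u)$ be the self-similar solution, and put $z=\log(r/r^*)$. Let $\omega$ be the supremum of the oscillation of $z$ over intervals of unit length in $\log t$. We show that $\omega=0$.

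\emph{Step 1: closeness of the coefficients.} Fix a time $T$. Rescale so that $T=1$ and $r(1)=r^*(1)$. By Lemma~\ref{lem:AB}, the following hold locally uniformly in $t>0$:
\begin{itemize}
\item $\Delta-\Delta^*=o(1)$ uniformly in $u$;
\item $\Delta'-(\Delta^*)'=o(1)$ locally uniformly in $u>0$;
\item $p-p^*=o(1)$, because $p^2=-\dot a$ and $p+Ct$ is monotone;
\item $D/D^*=1+o(1)$ uniformly in $u$, and $S\ge-Cu$, by semiconvexity of $D$.
\end{itemize}
The same statements hold after rescaling at any earlier time. In particular $\omega=o(1)$ and $t\dot s/s=2\zeta+o(1)$.

Put $y=u/\sqrt{s(t)}$ and fix $\kappa\in(1-4\zeta,\zeta)$. Let $\psi(y)=M(y)+c'y/(1+y^2)$, with $M$ as in the previous proof and $c'$ small. The function $t^{3\zeta-1}M(y)$ solves $\partial_t=D^*\partial_u^2$. Since $\kappa<1-3\zeta$ and $\kappa<\zeta$, the function $t^{-\kappa}\psi(y)$ is a strict supersolution. By the closeness above, it remains a supersolution for $D$.

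Let $(R_1,R_2)$ be $(R,R^*)$ in either order. Let $X$ be the diffusion with generator $D_1\partial_u^2$, run backwards in time from $(1,x)$ and absorbed at $0$. The supersolution gives
\begin{equation}\label{barrier}
\mathbf E_x\,\psi\big(X_t/\sqrt{s_1(t)}\big)\le Cxt^\kappa .
\end{equation}

\emph{Step 2: a renewal inequality.} Put $\rho=r_2-r_1$ and $Y=R_2-R_1-f_1\rho$. Let $\delta$ denote differences between the two solutions. A direct computation gives, for $u>0$,
\begin{equation}\label{Yeq}
\partial_tY-D_1Y''=\rho S_1+\tfrac12(\delta D)^2-\tfrac12(1-f_1)(\delta a)^2 .
\end{equation}

Below, $\eta>0$ is an arbitrarily small fixed exponent. The sum of the last two terms is at least $-C(\delta a)^2\min(y,1)$. It is also at least $\frac12f_1(\delta a)^2-\delta a\,\delta\Delta$, which decays like $y^{-18}$. It is therefore at least
\[
-Ct^{-\eta}(a^*)^2\,|\delta a/a^*|^{7/4}\,\psi(y).
\]

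We claim that the average of $(\delta a/a^*)^2$ over $[t/2,t]$ is at most $C\omega^{4/3}t^{-\eta}$. It suffices to explain this for $t=1$. We have $\dot\rho=-\frac12(a_1+a_2)\delta a$ and $|\rho|\le C\omega$. Since $\ddot r=ap^2$, Lemma~\ref{lem:AB} shows that $\ddot\rho$ is bounded and that its derivative is bounded on one side. Interpolation gives $|\dot\rho|\le C\omega^{1/2}$ everywhere, and $|\dot\rho|\le C\omega^{2/3}$ at distance at least $\omega^{1/3}$ from $t=1$. The claim follows.

Apply It\^o's formula to $Y$. The term at time $t\to0$ vanishes by \eqref{barrier}, as $\kappa>1-4\zeta$. Also $Y(1,x)=O(x^2)$, since $\rho(1)=0$. If $\omega>0$, then for all small $x$ we obtain
\begin{equation}\label{renew}
\int_0^1\frac\rho{r^*}\,d\Pi\le C\omega^{7/6},\qquad d\Pi=x^{-1}\,\mathbf E_xS_1(t,X_t)\,r^*(t)\,dt .
\end{equation}

The signed measure $\Pi$ has three properties.
\begin{itemize}
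\item \emph{It has exponential tails in $\log t$.} We have $S_1\ge-C\psi/t$ everywhere, and $|S_1|\le C\psi/t$ for $y\ge1$. Also $(\partial_t-D_1\partial_u^2)(1-f_1)=S_1$. So It\^o's formula for $(1-f_1)\vartheta(y)$, with a cutoff $\vartheta$, controls the positive part for $y\le1$. Now use \eqref{barrier}.
\item \emph{Its negative part has mass $o(1)$.} It\^o's formula gives $\mathbf E_x\int D_1\one_{X\le\eta'}\,dt\le\eta'x$, and $D_1\ge cu$ near $0$. So on compact time intervals the region $u\le\eta'$ contributes $O(\eta')$. Elsewhere use Lemma~\ref{lem:shape}, Step 1 and the tail bounds.
\item \emph{Its positive part has density at least $c$ on $99\%$ of $[e^{-1},1]$}, measured in $\log t$. Indeed, consider the law of $X$ size-biased by $X_t/x$. The previous bound and $\mathbf E_xX_t^2\le Cx$ show that it spends expected time $O(\eta')$ outside $[\eta',1/\eta']$. On that interval $S_1\ge c$.
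\end{itemize}

We have $\rho/r^*=\pm(e^{z-z(T)}-1)$. Pass to logarithmic time and use both orders of $(R_1,R_2)$. For each $T$ we obtain probability measures $\Pi_T^\pm$ on $(-\infty,T]$, with the first and third properties, such that
\begin{equation}\label{twosided}
\int z\,d\Pi_T^--o(\omega)\le z(T)\le\int z\,d\Pi_T^++o(\omega).
\end{equation}

\emph{Step 3: Doeblin's argument.} Fix a large $n$. Start the Markov chain with kernel $\Pi^+$ from $T'\in[T+n,T+2n]$, and stop it when it falls below $T$. It takes $O(n)$ steps on average, and its overshoot has exponential tails. It stops in any given half of $[T-\frac12,T]$ with probability at least $c$, uniformly in $n$. Indeed, with probability $\frac12$ it visits $[T,T+C]$, and from there boundedly many steps suffice.

Let $z_0$ be a median of $z$ on $[T-\frac12,T]$. By \eqref{twosided},
\[
z(T')\le(1-c)\max_{[T-n,T]}z+cz_0+\big(Ce^{-cn}+n\,o(1)\big)\omega .
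\]
The kernel $\Pi^-$ gives the symmetric lower bound. Let $\Omega\in[\omega,n\omega]$ be the supremum of the oscillation of $z$ over intervals of length $n$. Subtracting the two bounds gives
\[
\Omega\le(1-c)\Omega+2\big(Ce^{-cn}+n\,o(1)\big)\omega.
\]
Choosing $n$ large and then $\ep_0$ small forces $\omega=0$.

Thus $\rho=\delta a=0$. Then \eqref{Yeq} and \eqref{barrier} give $R_2\ge R_1$ for both orders, so $R=R^*$.
\end{proof}

\begin{cor}\label{cor:stab}
For each $B$ there is $\delta>0$ with the following property. Let $(R^n)_{n\ge0}$ be a sequence in $\cC_B$ with $\|R^0-R^*\|_\infty\le\delta$. Suppose that the errors $\|R^{n+1}-\cS_2R^n\|_\infty$ are at most $\delta$ and tend to $0$. Then $R^n\to R^*$.
\end{cor}
\begin{proof}
Choose a ball around $R^*$ in $\cC_B$ whose images under $\cS_s$, $1\le s\le2$, stay within $\ep_0$ of $R^*$. Suppose that such sequences leave the ball for arbitrarily small $\delta$. By continuity, their exit times tend to infinity. By compactness, their pasts seen from the exit times then converge to a non-constant ancient orbit. This contradicts Proposition~\ref{prop:stab}. So for small $\delta$ the sequence stays in the ball. Each of its limit points lies on an ancient orbit within $\ep_0$ of $R^*$, and hence equals $R^*$.
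\end{proof}

We call $R_0$ \emph{attracted} if $\cS_s(R_0/\int R_0)\to R^*$ as $s\to\infty$. By Corollary~\ref{cor:stab} and continuity, this is an open condition.

To see that it is not vacuous, let $\varkappa\ge0$ be smooth, compactly supported, positive definite and non-zero. The function $R_0=(R^**\varkappa(\cdot/\eta))\,\varkappa(\eta\,\cdot)$ satisfies (Gauss). After normalization it lies in $\cC_3$ and tends to $R^*$ as $\eta\to0$. So it is attracted for small $\eta$.

\section{Proof of the main results}\label{sec:proofs}

Put $r_j=R_j(0)$ and $I_j=\int R_j$, and define
\[
\bar R_j=\sqrt{s_j}\,R_j(\sqrt{s_j}\,\cdot)/I_j .
\]
We treat two regimes together. In the first, $\lambda$ is fixed and $N$ is large. In the second, $\lambda$ is small and $N\ge\lambda^{-2}$, and all constants are independent of $\lambda$.

The second regime needs an initial condition. Take $N=\lceil\lambda^{-2}\rceil$ and $j_*=\lceil\min J\rceil$. By \eqref{apriori} and \eqref{hrange}, $\sum_{l\le j_*}\bar a_l\lesssim\lambda\sqrt{j_*}$, with a logarithmic power that does not depend on $C_*$. If $C_*$ is large, Lemma~\ref{lem:height} shows that the heights in a cube of level $j_*$ tend to zero. By \eqref{cov}, as $\lambda\to0$,
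\begin{equation}\label{init}
s_{j_*}\to1,\qquad h_{j_*}\to1,\qquad \lambda^{-2}R_{j_*}\to R_0\ \text{ uniformly},\qquad R_{j_*}\le C\lambda^2w .
\end{equation}

\begin{lem}\label{lem:orbit}
In both regimes, $h_N^2\le Cs_N$, $r_N\asymp s_N^2/N$, and $\bar R_N\in\cC_B$ for a constant $B$. Fix $\Lambda>1$. As $N\to\infty$, uniformly over $N'\ge N$ with $s_{N'}\le\Lambda s_N$, the profile $\bar R_{N'}$ and the ratio $r_{N'}/r_N$ agree up to $o(1)$ with those produced by the flow $\cS_{\max(1,s_{N'}/s_N)}$ from $\bar R_N$.
\end{lem}
\begin{proof}
Sum Proposition~\ref{prop:flow}(2) over dyadic ranges of levels, starting from a large fixed level or from $j_*$. The errors are summable, so $h_N^2\le Cs_N$. All errors in Proposition~\ref{prop:flow} are thus powers of $N$ in the units given by $s_N$ and $N$. In the next three paragraphs, $o(1)$ denotes such a power.

\emph{Mass and Nash's argument.} Let $\nu_N=s_N^{5/2}/N$, and consider a chain from $j$ to $N$ with $N/j\in[2,4]$. Integrate Proposition~\ref{prop:flow}(1) against a smooth cutoff of width $hN^{\ep/10}$, and use \eqref{Rbasic}. This shows that $I$ is non-decreasing along the chain, up to $o(\nu_N)$.

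At $u=0$, the same formula says that each step lowers $\tilde R(0)$ by $\frac12\tilde a$ times the increment of $s$, up to the errors. The spectral measure of $\tilde R$ is dominated by that of $R$, so $\tilde a\ge\pi^2\tilde R(0)^3/(3I^2)$. These are steps (i) and (ii) of Lemma~\ref{lem:class}.

\emph{The amplitude exceeds the errors.} We show that $I_N\ge c\nu_N$. If $s_N\le1.01s_j$, then $\nu_N\le0.6\nu_j$. Hence
\[
I_N/\nu_N\ge\tfrac53I_j/\nu_j-o(1).
\]
Otherwise, choose $i$ in the chain with $s_i$ close to $(s_j+s_N)/2$. Nash's argument on $[j,i]$ gives $r_i\le C(I_N+o(\nu_N))/\sqrt{s_N}$. The Cauchy--Schwarz inequality on $[i,N]$ gives $(s_N-s_i)^2\le CNr_i+o(s_N^2)$. Together these give $I_N\ge c\nu_N$.

In either case the bound passes from $j$ to $N$. It remains to start the induction. For fixed $\lambda$, the second case occurs for arbitrarily large $N$ by \eqref{hrange}. For small $\lambda$, the bound holds when $\lambda^2N\le4$, by \eqref{Rbasic}, \eqref{init} and the same Cauchy--Schwarz inequality.

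\emph{Tails.} All errors are now small relative to $I_N/\sqrt{s_N}$. The scheme in Proposition~\ref{prop:flow}(3) is monotone. It is centered, its jumps are $o(\sqrt s)$, and its diffusivity in the time $s$ is at most $2$. By Taylor's formula, the strict supersolution of step (iii) of Lemma~\ref{lem:class} is a supersolution of this scheme. The additive errors are $o(1)$ times the barrier for $|u|\lesssim h$, and \eqref{Rbasic} covers larger $u$.

Let $B_j\ge1$ be minimal with $\bar R_j\in\cC_{B_j}$. We conclude that
\[
B_N\le(1+o(1))\max(1,B_js_j/s_N).
\]
So $B_N$ is bounded. In the second regime the first chain starts from \eqref{init}.

\emph{Conclusion.} We now have $r_N\asymp I_N/\sqrt{s_N}\ge cs_N^2/N$. Nash's inequality gives $\tilde a\ge cr_N/s_N$ on $[N/2,N]$. Summing the increments of $s$ gives $r_N\le Cs_N^2/N$. It also shows that $N'/N$ is bounded in the last statement.

Some level in $[N/2,N]$ has $\tilde a\le Cs_N/N$, and $\tilde R(0)-\tilde R(u)$ is non-increasing up to the errors. Hence the $\bar R_N$ are asymptotically equicontinuous. Along any sequence with $N\to\infty$, pass to a subsequence on which they converge. Apply Lemma~\ref{lem:wp} to the rescaled, piecewise constant interpolation of $(\tilde R_j)$.
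\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Fix $\Lambda$, and let $s_{N'}/s_N\to\Lambda$. By Lemma~\ref{lem:orbit}, Lemma~\ref{lem:class} and Proposition~\ref{prop:lower}, for large $N$,
\[
c\Lambda^{-\alpha}\le r_{N'}/r_N\le C\Lambda^{-1/4}.
\]
The constants do not depend on $\Lambda$. Iterating, and then letting $\Lambda\to\infty$, gives $s_N^{-\alpha-o(1)}\le r_N\le s_N^{-1/4+o(1)}$. Since $r_N\asymp s_N^2/N$, we get
\[
N^{\zeta-o(1)}\le\sqrt{s_N}\le N^{2/9+o(1)} .
\]
The same iteration shows that $s_j/s_N\le C(j/N)^{1/3}$ for large $j\le N$.

Let $N$ be the level of $\Lambda_L$, and take a chain from $j_*=\lceil\min J\rceil$ to $N$. By Lemma~\ref{lem:height},
\[
\|\varphi_0^L-\Phi_{j_*}(0)\|\le(\log N)^C(\Gamma+h_{j_*}),
\]
with $C$ independent of $C_*$. If $C_*$ is large, the right side is $o(\sqrt{s_N})$. Proposition~\ref{prop:flow}(1,4) and Lindeberg's theorem now give $\sigma_L^2\sim s_N$ and the Gaussian limit.

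Finally, Proposition~\ref{prop:flow}(1) gives $\std(\GE^L)^2\sim|\Lambda_L|\,r_N$. This proves \eqref{scaling}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
The first statement was proved at the end of Section~\ref{sec:stab}. Let $R_0$ be attracted. Take $B$ from Lemma~\ref{lem:orbit} and $\delta$ from Corollary~\ref{cor:stab}. Choose $s_0$ large, so that $\cS_{s_0}(R_0/\int R_0)$ is within $\delta/2$ of $R^*$.

By \eqref{init}, Proposition~\ref{prop:flow} and Lemma~\ref{lem:wp}, for small $\lambda$ there is a level $N_0\ge\lambda^{-2}$ with $\|\bar R_{N_0}-R^*\|_\infty\le\delta$. Let $N_{n+1}$ be the first level after $N_n$ at which $s$ exceeds $2s_{N_n}$.

By Lemma~\ref{lem:orbit}, the errors $\|\bar R_{N_{n+1}}-\cS_2\bar R_{N_n}\|_\infty$ are all at most $\delta$ if $\lambda$ is small, and they tend to $0$. So $\bar R_{N_n}\to R^*$ by Corollary~\ref{cor:stab}. Hence $r_{N_{n+1}}/r_{N_n}\to2^{-\alpha}$, and $r_N=s_N^{-\alpha+o(1)}$. Since $r_N\asymp s_N^2/N$ and $\sigma_L^2\sim s_N$, we obtain $\sigma_L=(\log L)^{\zeta+o(1)}$. The formula for the energy follows from \eqref{scaling}.
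\end{proof}

\section{Open questions and extensions}\label{sec:open}

\subsection{Global attraction}
Is $R^*$ the only ancient orbit in $\cC_1$? By Lemma~\ref{lem:orbit}, every limit point of $(\bar R_N)$ lies on an ancient orbit. A positive answer to this deterministic question would therefore extend Theorem~\ref{thm:exact} to every $R_0$ and every $\lambda$.

\subsection{Sharper asymptotics}
The errors in Proposition~\ref{prop:flow} are powers of $N$, but the stability argument uses compactness. A quantitative version of it should show that $\sigma_L/(\log L)^\zeta$ converges.

\subsection{Higher codimension}
The order structure of real-valued heights is essential in Lemma~\ref{lem:resp} and Proposition~\ref{prop:markov}. We do not know how to replace it when there are two or more transversal directions.

\end{document}
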